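\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\G{{\mathcal G}}
\def\K{{\mathcal K}}
\def\M{{\mathcal M}}
\def\S{{\mathcal S}}
\def\que{{\mathbb Q}}
\def\zed{{\mathbb Z}}
\def\Rec{\operatorname{Rec}}
\def\LL{\langle\!\langle}
\def\GG{\rangle\!\rangle}
\begin{document}
\title{Unsolvable problems about 2-knots and homology 4-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper is about decision problems for knotted surfaces in dimension four and for their groups. As in Gonz\'alez-Acu\~na, Gordon and Simon \cite{GGS}, let $\K_n$ be the class of groups of $n$-knots in $S^{n+2}$. Let $\S$, $\M$ and $\G$ be the classes of groups of closed orientable surfaces in $S^4$, in a 1-connected 4-manifold, and in an arbitrary 4-manifold. Then
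$$\K_0\subsetneq\K_1\subsetneq\K_2\subsetneq\K_3\subsetneq\S\subsetneq\M\subsetneq\G .$$
For $\B\subset\A$, the problem $\Rec(\A,\B)$ is to decide, from a finite presentation of a group in $\A$, whether the group lies in $\B$.

The main theorem of \cite{GGS} says that $\Rec(\A,\B)$ is unsolvable whenever $\B\subsetneq\A$ are in this chain and $\A\supset\K_3$. Its authors observe that $\Rec(\K_1,\K_0)$ is solvable, and conjecture unsolvability in the remaining case $\A=\K_2$.

We prove this with $\K_2$ replaced by $\K_2^h$, the class of groups of smooth 2-knots in homotopy 4-spheres. One has $\K_2\subset\K_2^h\subset\K_3$. By Freedman's theorem \cite{Fr}, every member of $\K_2^h$ is the group of a locally flat 2-knot in the topological 4-sphere.

\begin{thm}\label{main}
Let $\B\subsetneq\A$ be two of the classes $\K_0,\K_1,\K_2^h,\K_3,\S,\M,\G$. Then $\Rec(\A,\B)$ is unsolvable unless $(\A,\B)=(\K_1,\K_0)$.
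\end{thm}

The paper \cite{GGS} ends with three questions. The first two ask whether a 2-knot group can have unsolvable word problem, and whether every finitely presented group embeds in a 2-knot group. For $\K_2^h$, and hence for topological 2-knots, both answers are yes.

\begin{thm}\label{universal}
There is a smooth 2-knot in a homotopy 4-sphere $\Sigma$ whose group contains a copy of every finitely presented group. Moreover $\Sigma\,\#\,(S^2\times S^2)$ is diffeomorphic to $S^2\times S^2$.
\end{thm}

It follows that the 4-sphere cannot be recognized up to homeomorphism.

\begin{thm}\label{sphere}
Let $Z$ be a closed connected smooth 4-manifold. There is no algorithm which decides whether a given triangulated closed 4-manifold is
\begin{itemize}
\item[(1)] homeomorphic to $Z$, or
\item[(2)] diffeomorphic to $Z\,\#\,(S^2\times S^2)$.
\end{itemize}
For $Z=S^4$, statement {\rm(1)} holds even if the input is known to be a homology sphere.
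\end{thm}

Unrecognizable 4-manifolds go back to Markov \cite{Ma}. After work of Gordon \cite{Go} and Tancer \cite{Ta}, Kegel, Li and Ren \cite{KLR} showed that $\#_n(S^2\times S^2)$ is unrecognizable topologically for $n\ge7$ and smoothly for $n\ge9$. They also report that Gordon has obtained $n=8$ in both categories. Theorem~\ref{sphere} lowers these bounds to $n\ge 0$ and $n\ge1$.

The third question of \cite{GGS} asks, for each $g$, whether unknottedness of surfaces of genus $g$ in $S^4$ is decidable. A surface is \emph{unknotted} if it bounds a handlebody. Part (1) below answers the question as posed for every $g\geq2$.

\begin{thm}\label{knotting}
\begin{itemize}
\item[(1)] Let $g\ge2$. No algorithm decides whether a smooth closed orientable surface of genus $g$ in the standard $S^4$ is smoothly unknotted.
\item[(2)] Let $g\ge0$. No algorithm decides whether such a surface in $\Sigma$ is smoothly unknotted, and none decides whether it is topologically unknotted.
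\end{itemize}
\end{thm}

The analogue for $n$-knots with $n\ge3$ is due to Nabutovsky and Weinberger \cite{NW}. For a result of Gordon on non-orientable surfaces see \cite{DKLR}.

We do not know whether $\Sigma$ is diffeomorphic to $S^4$. Thus we do not prove the conjecture of \cite{GGS} for the class $\K_2$ itself, nor that $S^4$ is smoothly unrecognizable. Both would follow if this one homotopy sphere were standard.

The difficulty is that in dimension four the Euler characteristic limits the number of relations one may impose. We get around this by making one relation do the work of many, in the group of a connected sum of twist-spun knots with coprime twists. That a single relation can abelianize such a group was noticed by Kanenobu \cite{Ka}; see also \cite{JKRS}. We also use amalgamation of 2-knot groups over finite cyclic subgroups, which goes back to Gonz\'alez-Acu\~na and Montesinos \cite{GM}. The passage from the word problem to the recognition problems follows Sections 4 and 7 of \cite{GGS}.

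Section~2 collects facts about twist-spun trefoils and surgery. Section~3 proves the algebraic embedding theorem on which everything rests, and Section~4 deduces Theorem~\ref{universal}. Theorems~\ref{main} and \ref{sphere} are proved in Section~5, and Theorem~\ref{knotting} in Section~6.

\section{Twist-spun trefoils and surgery on circles}

We pass freely between the smooth and PL categories, and manifolds are given to algorithms as triangulations. We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}y^{-1}xy$, and $\LL\ \GG$ denotes normal closure. Statements of \cite{GGS} are numbered as in the arXiv version.

Let
$$B_q=\langle a,b : aba=bab,\ a^q=b^q\rangle,\qquad \Delta=aba,\qquad \lambda=\Delta^2a^{-6},$$
and let $F_q$ be the commutator subgroup of $B_q$. By Zeeman \cite{Z}, $B_q$ is the group of the $q$-twist spun trefoil, $a$ is a meridian, and $F_q$ is the fundamental group of the $q$-fold cyclic branched cover of the trefoil. Thus $F_3$ is the quaternion group of order 8, and $F_q$ is torsion-free for $q\ge7$ because the cover is then aspherical \cite{Mi2}.

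\begin{lem}\label{trefoil}
Let $q$ be a prime with $q=3$ or $q\ge7$.
\begin{itemize}
\item[(1)] Conjugation by $\Delta$ interchanges $a$ and $b$. The elements $\Delta^2$ and $a^q$ are central.
\item[(2)] $B_q=F_q\rtimes\langle a\rangle$, and $F_q$ is generated by the conjugates of $b^{-1}a$ by the powers of $a$.
\item[(3)] $\lambda$ lies in $F_q$ and commutes with $a$. It has order $2$ if $q=3$ and infinite order if $q\ge7$.
\end{itemize}
\end{lem}

\begin{proof}
Part (1) is immediate from the relations. The conjugates in (2) lie in $F_q$ and generate a normal subgroup with cyclic quotient, which gives (2).

For (3), $\lambda$ has exponent sum zero, and it commutes with $a$ by (1). Map $B_q$ to $SL(2,q)$ by
$a\mapsto\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$,
$b\mapsto\left(\begin{smallmatrix}1&0\\-1&1\end{smallmatrix}\right)$.
Then $\Delta^2\mapsto-I$, so $\lambda\ne1$. This suffices for $q\ge7$. For $q=3$, $\lambda$ is a non-trivial central element of the quaternion group.
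\end{proof}

Let $M$ be a closed connected spin 4-manifold and let $\alpha\in\pi_1(M)$. Represent $\alpha$ by an embedded circle. For exactly one of its two framings the spin structure extends over the trace of the surgery. Let $M_\alpha$ be the spin manifold obtained by surgery with this framing. We use the following standard facts.

\begin{itemize}
\item[(S1)] Homotopic circles in a 4-manifold are isotopic, so $M_\alpha$ depends only on the conjugacy class of $\alpha^{\pm1}$. Also $\pi_1(M_\alpha)=\pi_1(M)/\LL\alpha\GG$ and $\chi(M_\alpha)=\chi(M)+2$.
\item[(S2)] $(M_\alpha)_\beta=(M_\beta)_\alpha$. If $\alpha=1$ then $M_\alpha=M\,\#\,(S^2\times S^2)$.
\item[(S3)] If $\chi(M)=0$ and $\alpha$ normally generates $\pi_1(M)$, then $M_\alpha$ is a homotopy sphere. The belt sphere of the surgery is a 2-knot in $M_\alpha$ with group $\pi_1(M)$.
\item[(S4)] Surgery on the $q$-twist spun trefoil gives a spin manifold $M(q)$ with $\pi_1=B_q$, $\chi=0$ and $M(q)_a=S^4$.
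\end{itemize}

If $\chi(M)=\chi(M')=0$, then $(M\,\#\,M')_\alpha$ again has $\chi=0$ for any $\alpha$. All our manifolds with $\chi=0$ are built in this way.

When a circle is specified by a word, surgery on it with either framing can be carried out algorithmically, as in Markov's theorem; see \cite{BHP}, \cite{FHK}. We shall never need to compute which framing is the spin one.

\section{An embedding theorem}

Let $q_0,\dots,q_N$ be distinct primes, each equal to $3$ or at least $7$, and let $Q$ be their product. Amalgamate the groups $B_{q_i}$ along their meridians to get
$$A=\langle c,b_0,\dots,b_N : cb_ic=b_icb_i,\ c^{q_i}=b_i^{q_i},\ 0\le i\le N\rangle .$$
The element $c^Q$ is central in $A$, and $c$ normally generates $A$. Write $F^{(i)}$ and $\lambda_i$ for the copies of $F_{q_i}$ and $\lambda$ in the $i$-th factor, and put
$$\Phi=\langle\lambda_0,\dots,\lambda_N\rangle .$$
Every element of $\Phi$ commutes with $c$.

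Choose $k_i$ with $k_i\equiv1 \pmod{q_i}$ and $k_i\equiv0\pmod{q_j}$ for $j\ne i$. Set
$$\alpha_i=c^{k_i},\qquad\beta_i=b_i^{k_i},\qquad\delta_i=\alpha_i\beta_i\alpha_i,\qquad P_i=\langle\alpha_i,\beta_i\rangle .$$
The elements $\alpha_i$ and $\beta_i$ are obtained from $c$ and $b_i$ by multiplying by $c^{k_i-1}$, which is central in the $i$-th factor. Hence:
\begin{itemize}
\item[(a)] conjugation by $\delta_i$ interchanges $\alpha_i$ and $\beta_i$;
\item[(b)] $\lambda_i=\delta_i^2\alpha_i^{-6}\in P_i$, and $P_i\subset F^{(i)}\langle\alpha_i\rangle$;
\item[(c)] for $j\neq i$, the element $\alpha_j$ commutes with the whole $i$-th factor.
\end{itemize}

For each $j$ choose a set $I_j\subset\{0,\dots,j-1\}$, elements $g_{ij}\in\Phi$ for $i\in I_j$, and an element $w_j\in\Phi$. Put
$$U_j=\Big(\prod_{i\in I_j}\delta_i^{\,g_{ij}}\Big)w_j,\qquad V_j=[\delta_j,U_j],\qquad W=V_0V_1\cdots V_N .$$

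\begin{lem}\label{separate}
In any quotient of $A$ the following are equivalent.
\begin{itemize}
\item[(1)] $W$ commutes with $c$.
\item[(2)] For every $j$, the subgroup $P_j$ commutes elementwise with $w_j$ and with $P_i^{\,g_{ij}}$ for all $i\in I_j$.
\item[(3)] $W=1$.
\end{itemize}
\end{lem}

\begin{proof}
Clearly (2) implies (3) and (3) implies (1). Assume (1). By (c), $\alpha_j$ commutes with $U_j$ and with $V_i$ for all $i<j$.

We show by downward induction on $j$ that $U_j$ centralizes $P_j$, so that $V_j=1$. Suppose $V_i=1$ for all $i>j$. Then $W=V_0\cdots V_j$. Since $\alpha_j$ commutes with $W$, it commutes with $V_j=\delta_j^{-1}U_j^{-1}\delta_jU_j$. Dropping the subscript and using (a), we have
$$\alpha=\alpha^{V}=\big((\beta^{U^{-1}})^{\delta}\big)^{U}.$$
As $U$ commutes with $\alpha$, this gives $\beta^{U^{-1}}=\alpha^{\delta^{-1}}=\beta$. So $U$ commutes with both $\alpha$ and $\beta$, as required.

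Now let $C$ be the centralizer of $P_j$. It contains $U_j$, and it contains $\alpha_i$ for $i\ne j$. If $I_j$ is non-empty, write $U_j=\delta_i^{\,g}R$, where $\delta_i^{\,g}$ is the first factor. Both $R$ and $g$ commute with $\alpha_i$. Therefore $C$ contains
$$U_j\alpha_iU_j^{-1}=\beta_i^{\,g}\qquad\text{and}\qquad\alpha_i=\alpha_i^{\,g}.$$
Hence $P_i^{\,g}\subset C$ and $R\in C$. Repeat the argument with $R$ in place of $U_j$ until only $w_j$ is left. This proves (2).
\end{proof}

There is no restriction on which of the $\lambda_i$ occur in $g_{ij}$ and $w_j$. This freedom allows us to encode an arbitrary group.

\begin{thm}\label{embed}
For every finitely presented group $G$ there are a group $A$ as above and an element $W\in A$ with the following properties, where $\bar A=A/\LL W\GG$.
\begin{itemize}
\item[(1)] $\LL W\GG=\LL[c,W]\GG$.
\item[(2)] The image of $\Phi$ in $\bar A$ contains a copy of $G$, which together with $c$ generates a subgroup $G\times\langle c\rangle\cong G\times\zed$.
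\end{itemize}
\end{thm}

\begin{proof}
By \cite[Proposition 3.1 and Theorem 3.3]{GGS}, $G$ embeds in a finitely presented perfect group, and that group embeds in some $E\in\K_3$. So $G\subset[E,E]$, and $H_1(E)\cong\zed$ and $H_2(E)=0$ by \cite{Ke}. Choose a presentation
$$E=\langle x_1,\dots,x_n : r_1,\dots,r_m\rangle,\qquad m\ge1,$$
in which every $x_i$ is non-zero in $H_1(E)$, and so has infinite order.

Let $N=n+m$. Take $q_N=3$, and let $q_0,\dots,q_{N-1}$ be distinct primes, each at least 7. For $1\le j\le m$ define elements of $\Phi$ by
$$\rho_j=r_j(\lambda_1,\dots,\lambda_n),\qquad t_j=\lambda_{n+j},\qquad s_0=\lambda_0,\qquad s_j=t_j^{\,s_{j-1}},$$
and put $s=s_m$. Since $s$ is conjugate to $\lambda_N$, we have $s^2=1$.

Define $W$ as above, taking $I_0=\emptyset$ and $w_0=1$, and choosing the remaining data so that condition (2) of Lemma~\ref{separate} reads:
\begin{itemize}
\item[(i)] for $1\le i\le n$, $P_i$ commutes with $P_l^{\,s}$ for $1\le l<i$, and with $\lambda_i^{\,s}$;
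\item[(ii)] for $1\le j\le m$, $P_{n+j}$ commutes with $P_1,\dots,P_n$, and with $s_{j-1}\rho_js_{j-1}^{-1}$.
\end{itemize}
Statement (1) is then part of Lemma~\ref{separate}. For (2) we construct a homomorphism $\iota:[E,E]\to\bar A$ and then show that it is injective.

\smallskip
\emph{Construction of $\iota$.} We work in $\bar A$, where (i) and (ii) hold. Let $L=\langle\lambda_1,\dots,\lambda_n\rangle$. By (i), $\lambda_i$ commutes with $\lambda_l^{\,s}$ for $l\le i$. Conjugating by the involution $s$ shows that $\lambda_l$ commutes with $\lambda_i^{\,s}$. So $L$ commutes elementwise with $L^s$.

We claim that $s_j$ commutes with $\rho_1,\dots,\rho_j$. By (ii), $t_j$ centralizes $L$. By induction, then, both $t_j$ and $s_{j-1}$ commute with $\rho_1,\dots,\rho_{j-1}$, and hence so does $s_j$. The last relation in (ii) says that $s_j$ commutes with $\rho_j$. This proves the claim.

In particular $\rho_j=\rho_j^{\,s}\in L^s$, so every $\rho_j$ is central in $L$. Write $E=F/R$ with $F$ free on the $x_i$. The map $F\to L$ given by $x_i\mapsto\lambda_i$ kills $[F,R]$. Since $H_2(E)=0$, Hopf's formula gives $[F,F]/[F,R]\cong[E,E]$. Restricting the map to $[F,F]$ defines $\iota$.

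\smallskip
\emph{Injectivity of $\iota$.} Form $\hat E$ from $E$ by amalgamating $F^{(i)}$ along $\lambda_i=x_i$, for $1\le i\le n$. These elements have infinite order, so $E$ embeds in $\hat E$. Let
$$T=F^{(n+1)}*\cdots*F^{(N)},\qquad S=F^{(0)}*T .$$
Conjugation by $c$ is an automorphism of each $F^{(i)}$ which fixes $\lambda_i$. These automorphisms combine to give an automorphism $\varphi$ of $S$ preserving $T$, and an automorphism $\varphi$ of $\hat E$ which is the identity on $E$.

Let $\Omega$ be the set of right cosets of $T$ in $S$, and let $D$ be the restricted direct product of copies $\hat E_\omega$ of $\hat E$, for $\omega\in\Omega$. Form the wreath product $D\rtimes S$, in which $(e_\omega)^u=e_{\omega u}$. The rule $\varphi(e_\omega)=\varphi(e)_{\varphi(\omega)}$ extends $\varphi$ to this group. Put
$$H=(D\rtimes S)\rtimes_\varphi\langle c\rangle,$$
with $c$ of infinite order. Identify $\hat E$ with the copy indexed by the coset $T$. This copy is normalized by $c$ and centralized by $T$. By Lemma~\ref{trefoil}(2), the inclusions of the $F^{(i)}$ in $\hat E$ and $S$, together with $c\mapsto c$, define a homomorphism $A\to H$.

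We check (i) and (ii) in $H$. By (b) and (c), and because $c$ centralizes $\Phi$, it is enough to check them with each $P_i$ replaced by $F^{(i)}$.

If $1\ne t\in T$ and $u\in S\setminus T$, then $t^u\notin T$, since $T$ is a free factor. As $s_0\notin T$, induction gives $s\notin T$. So $\hat E$ and $\hat E^{\,s}$ are different factors of $D$, and (i) holds. Condition (ii) holds because $T$ centralizes $\hat E$ and $\rho_j$ maps to $r_j=1\in E$.

Thus $W$ maps to $1$, and we obtain a homomorphism $\bar A\to H$. Its composite with $\iota$ is the inclusion of $[E,E]$ in $\hat E$. Since $E$ and $c$ generate $E\times\langle c\rangle$ in $H$, statement (2) follows.
\end{proof}

\section{A universal 2-knot group}

By Higman \cite{Hig} there is a finitely presented group $G$ which contains every finitely presented group. From now on $A$, $W$ and $\bar A$ are those given by Theorem~\ref{embed} for this $G$.

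Our next step is to derive the relation $[c,W]=1$ from a relation $Y^2=1$, where $Y$ normally generates a larger group.

Choose a prime $p\ge7$ different from all the $q_i$. Let $B=B_p$, with $a,b,\Delta,\lambda$ as in Section~2, and put
$$\Pi=B*_{\lambda=c}A .$$
The central elements $a^p$ and $\Delta^2$ of $B$ have the coprime classes $p$ and $6$ in $H_1(B)=\zed$. So we can multiply $\Delta$ by a central element to obtain an element $y\in B$ of class $1$. Note that $y^2$ is central in $B$. Define
$$Y=Wy\in\Pi .$$

\begin{prop}\label{square}
\begin{itemize}
\item[(1)] $Y$ normally generates $\Pi$.
\item[(2)] The group $\Gamma=\Pi/\LL Y^2\GG$ is the amalgamated product $\big(B/\langle y^2\rangle\big)*_{\lambda=c}\bar A$. In particular $\Gamma$ contains $\bar A$, and $Y$ has order $2$ in $\Gamma$.
\end{itemize}
\end{prop}

\begin{proof}
Choose a multiple $k$ of $Q$ with $-6k\equiv1\pmod p$, and let
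$$\gamma=c^k=\lambda^k=\Delta^{2k}a^{-6k}.$$
Then $\gamma$ is central in $A$, so it commutes with $W$. On $B$, conjugation by $\gamma$ agrees with conjugation by $a$. Put $y'=y^\gamma$. Then $(y')^2=y^2$, and
$$d:=y(y')^{-1}=\Delta a^{-1}\Delta^{-1}a=b^{-1}a .$$

(1) Suppose $Y=1$. Then $y=W^{-1}$ commutes with $\gamma$, so $d=1$ and the image of $B$ is abelian. Hence $c=\lambda=1$, which kills $A$. Then $y=W^{-1}=1$, which kills $B$.

(2) Suppose $Y^2=1$, that is, $WyW=y^{-1}$. Conjugating by $\gamma$ gives $Wy'W=(y')^{-1}$. Therefore
$$WdW^{-1}=(WyW)(Wy'W)^{-1}=y^{-1}y'=y\,(y')^{-2}y'=d .$$
So $W$ commutes with $d$ and with $\gamma$. By Lemma~\ref{trefoil}(2) it commutes with all of $F_p$, and in particular with $\lambda=c$. Theorem~\ref{embed}(1) now gives $W=1$, and then $y^2=1$.

Conversely, $W=y^2=1$ implies $Y^2=1$. So $\Gamma=\Pi/\LL W,y^2\GG$. The element $c$ has infinite order in $\bar A$. The element $\lambda$ has infinite order in $B/\langle y^2\rangle$, because $\langle y^2\rangle\cap F_p=1$. Hence $\Gamma$ is the stated amalgam. Finally, $Y=y$ is non-trivial in $H_1(B/\langle y^2\rangle)=\zed/2$.
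\end{proof}

\begin{proof}[Proof of Theorem~\ref{universal}]
We first realize $A$ and $\Pi$. Take the connected sum of the $M(q_i)$, and for $i=1,\dots,N$ do surgery on a circle identifying the $i$-th meridian with the $0$-th. The result $M_A$ has fundamental group $A$ and $\chi=0$. Doing the surgery on $c$ first and using (S2) and (S4), we find
$$(M_A)_c=S^4 .$$
Similarly $M_\Pi=(M(p)\,\#\,M_A)_{\lambda c^{-1}}$ has fundamental group $\Pi$ and $\chi=0$, and
$$(M_\Pi)_a=(M_A)_c=S^4 .$$

Take a new copy of $B_3$. Call its meridian $\mu$, and let $h$ be its element $\lambda$, which has order 2. Put
$$M=(M_\Pi\,\#\,M(3))_{Yh^{-1}} .$$
Then $\chi(M)=0$, and by Proposition~\ref{square}(2)
$$\pi:=\pi_1(M)=\Gamma*_{Y=h}B_3 .$$
This group contains $G$. By Proposition~\ref{square}(1), $\pi/\LL\mu\GG=\Pi/\LL Y\GG=1$. So by (S3), $\pi$ is the group of a 2-knot in the homotopy sphere
$$\Sigma=M_\mu=(M_\Pi)_Y .$$

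Finally, $a$ is trivial in $\pi_1(\Sigma)$, and $Y$ is trivial in $\pi_1((M_\Pi)_a)$. By (S2),
$$\Sigma\,\#\,(S^2\times S^2)=((M_\Pi)_Y)_a=((M_\Pi)_a)_Y=S^2\times S^2 .$$
(This exchange of circles is Markov's device.)
\end{proof}

\section{The unsolvability of some recognition problems}

Fix a torsion-free finitely presented group $G_0$ with unsolvable word problem \cite{CM}, and fix an embedding $G_0\subset G\subset\bar A\subset\pi$. A word $w$ in the generators of $G_0$ can be rewritten effectively as a word in the $\lambda_i$, which we also call $w$. The statement ``$w=1$'' always refers to $G_0$. If $w\ne1$, then $w$ has infinite order.

\begin{prop}\label{knots}
For each $w$ there is a 2-knot $K_w$ in $\Sigma$ with group
$$\pi_w=\langle\pi,\sigma : w^\sigma=w\mu\rangle .$$
If $w=1$ then $K_w$ is smoothly unknotted. If $w\ne1$ then $\pi_w$ contains $\pi$.
\end{prop}

\begin{proof}
We follow \cite[Section 7]{GGS}. Let $K_0$ be an unknotted 2-sphere in a ball in $M$, with meridian $\sigma$. Then $\pi_1(M\setminus K_0)=\pi*\langle\sigma\rangle$. Do surgery on a circle $\ell\subset M\setminus K_0$ representing $w^\sigma(w\mu)^{-1}$. In $M$ this circle is homotopic to $\mu^{-1}$, so the result is $\Sigma$. Let $K_w$ be the image of $K_0$. Its group is $\pi_w$.

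If $w=1$, then $\ell$ can be isotoped in $M\setminus K_0$ off the ball, so $K_w$ is unknotted.

Suppose $w\ne1$. There is a homomorphism $\pi\to\zed$ which kills $\Gamma$ and sends $\mu$ to $1$. So $w\mu$, like $w$, has infinite order, and $\pi_w$ is an HNN extension of $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The members of $\K_2^h$ are exactly the fundamental groups of closed orientable 4-manifolds with $\chi=0$ that are normally generated by one element. So their finite presentations are recursively enumerable, and the problems are well posed in the sense of \cite{GGS}. The cases not involving $\K_2^h$ are treated in \cite{GGS}.

Let $\A=\K_2^h$. A presentation of $\pi_w\in\K_2^h$ can be computed from $w$. If $w=1$ then $\pi_w\cong\zed$. If $w\neq1$ then $\pi_w$ has torsion, and so is not in $\K_1$. Hence $\Rec(\K_2^h,\K_0)$ and $\Rec(\K_2^h,\K_1)$ are unsolvable.

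Let $\B=\K_2^h$. The proof of \cite[Theorem 3.6]{GGS} effectively assigns to each finite presentation a group $K\in\K_3$. If the presented group is trivial then $K\cong\zed$. Otherwise the commutator subgroup $K'$ satisfies $H_1(K';\que)=0$ and $H_2(K';\que)\neq0$.

In the second case $K\notin\K_2^h$, for the same reason as in \cite{GGS}. Indeed, surgery on a 2-knot with group $K$ would give a homology $S^1\times S^3$ with fundamental group $K$. Its infinite cyclic cover $X$ has $H_2(X;\que)\cong H^1(X;\que)=0$ by Milnor duality \cite{Mi1}. But $H_2(X;\que)$ maps onto $H_2(K';\que)$, a contradiction. Since the triviality problem is unsolvable, so is $\Rec(\A,\K_2^h)$ for every $\A\supset\K_3$ in the list.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sphere}]
Let $M'$ be a second copy of $M$, with corresponding elements $\mu'$ and $w'$. Let $X_w$ be obtained from $M\,\#\,M'$ by surgery on two circles representing $\mu(w')^{-1}$ and $\mu'w^{-1}$, with any framings. Then
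$$\pi_1(X_w)=\langle\pi,\pi' : \mu=w',\ w=\mu'\rangle .$$
This group is perfect and $\chi(X_w)=2$, so $X_w$ is a homology sphere.

Suppose $w\ne1$. In $\pi=\Gamma*_{\zed/2}B_3$, the elements $w\in\Gamma$ and $\mu\in B_3$ have infinite order, so no non-trivial power of either lies in the amalgamated subgroup. Hence they freely generate a free group of rank 2. It follows that $\pi_1(X_w)$ is an amalgamated product of $\pi$ and $\pi'$, and is non-trivial. By Grushko's theorem, $\pi_1(Z\,\#\,X_w)$ is not isomorphic to $\pi_1(Z)$.

Suppose $w=1$. Then the two circles are homotopic to $\mu$ and $\mu'$. So $X_w$ is a homotopy sphere, and is homeomorphic to $S^4$ \cite{Fr}. Thus $Z\,\#\,X_w$ is homeomorphic to $Z$ if and only if $w=1$, which proves (1).

If $w=1$, then for one of the four choices of framings $X_w=\Sigma\,\#\,\Sigma$. For that choice, Theorem~\ref{universal} shows that $Z\,\#\,(S^2\times S^2)\,\#\,X_w$ is diffeomorphic to $Z\,\#\,(S^2\times S^2)$. If $w\ne1$, this happens for no choice. An algorithm as in (2), applied to the four manifolds, would therefore solve the word problem in $G_0$.
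\end{proof}

\section{The knotting problem}

We use orientation-compatible 1-handles on surfaces, for which see \cite{Bo} or \cite[Section 2]{JKRS}. The core of a 1-handle represents an element $x$ of the group of the surface. Attaching the handle adds the relation $[\sigma,x]=1$, where $\sigma$ is a meridian. If the group of the surface is $\zed$, all 1-handles on it are equivalent to the trivial one. In particular, attaching a 1-handle to an unknotted surface gives an unknotted surface.

\begin{proof}[Proof of Theorem~\ref{knotting}]
(2) Add $g$ trivial 1-handles to the knot $K_w$ of Proposition~\ref{knots}. The resulting surface is smoothly unknotted if $w=1$. If $w\ne1$ its group is not $\zed$, so it is topologically knotted.

These conclusions hold for both framings of $\ell$, and at least one framing has $\Sigma$ as the ambient manifold. Such a framing can be found by searching through subdivisions for a PL homeomorphism with $\Sigma$. So the construction is effective, and (2) follows.

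\smallskip
(1) Let $K_0$ be an unknotted 2-sphere in a ball in $M_A$, with meridian $\sigma$. Let $\ell\subset M_A\setminus K_0$ be a circle representing $\sigma^{-1}c^Q\sigma c^{-Q-1}$. In $M_A$ it is homotopic to $c^{-1}$, so surgery on it gives the standard $S^4$. The image of $K_0$ is a 2-knot $K\subset S^4$, independent of $w$, with group
$$\langle A,\sigma : (c^Q)^\sigma=c^{Q+1}\rangle .$$
Let $T_w$ be the torus obtained from $K$ by attaching a 1-handle $h_w$ whose core represents $x=Wwc^Q$. Let $F_w$ be $T_w$ with $g-1$ trivial handles added. These surfaces can be constructed effectively from $w$, and they have the same group $J_w$.

We compute $J_w$. Since $c^Q$ is central in $A$, it commutes with $x$. Conjugating by $\sigma$, which commutes with $x$, shows that $c^{Q+1}$ commutes with $x$. So $c$ commutes with $x$. It also commutes with $w\in\Phi$, and therefore with $W$. By Theorem~\ref{embed}(1), $W=1$ in $J_w$. Hence
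$$J_w=\langle\bar A,\sigma : (c^Q)^\sigma=c^{Q+1},\ (wc^Q)^\sigma=wc^Q\rangle .$$

Suppose $w\ne1$. By Theorem~\ref{embed}(2), each of the pairs $(c^Q,wc^Q)$ and $(c^{Q+1},wc^Q)$ is a basis of a free abelian subgroup of rank 2 in $\bar A$. So $J_w$ is an HNN extension of $\bar A$, and $F_w$ is knotted.

Suppose $w=1$. Then $c^Q=c^{Q+1}$, so $c=1$ and $J_w\cong\zed$. All 1-handles on $T_w$ are therefore equivalent. Since $g\ge2$, we may replace one of the trivial handles of $F_w$ by a handle $h'$ attached to $K_0$ in $M_A\setminus\ell$, with core representing $c^Q$. Thus $F_w$ is obtained by adding handles to the torus $K+h'$, and it suffices to show that this torus is unknotted.

The complement of $K_0+h'$ in $M_A$ has group $\langle A,\sigma:[\sigma,c^Q]=1\rangle$. In this group $\ell$ represents $c^{-1}$. So $\ell$ can be isotoped, in the complement of $K_0+h'$, to a circle that misses the ball containing $K_0$. After this isotopy, the surgery gives $S^4$ with $K_0$ unknotted. Hence $K+h'$ is an unknotted sphere with one handle attached, and is unknotted.

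So $F_w$ is smoothly unknotted if and only if $w=1$.
\end{proof}

\subsection*{Remarks}
\begin{itemize}
\item[(1)] The tori $T_w$ lie in the standard $S^4$. Thus some smooth torus in $S^4$ has a group containing every finitely presented group, and no algorithm decides whether the group of a smooth torus in $S^4$ is $\zed$.
\item[(2)] If $\Sigma$ is diffeomorphic to $S^4$, then $\pi$ and all the $\pi_w$ lie in $\K_2$, and $\Sigma\,\#\,\Sigma=S^4$. The conjectures of \cite{GGS} on 2-knots would then hold as stated, and $S^4$ would be smoothly unrecognizable. Exotic 4-spheres have recently been announced \cite{OA}, so this hypothesis cannot be taken for granted.
\end{itemize}

We end with two questions.
\begin{itemize}
\item[(1)] \emph{Can $\Sigma$ be chosen diffeomorphic to $S^4$? Is $\K_2^h=\K_2$?}
\item[(2)] \emph{Is smooth unknottedness in the standard $S^4$ undecidable in genus $0$ and genus $1$?}
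\end{itemize}

\end{document}
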